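# A short proof of the existence of regular de Rham lifts for classical groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lin proved that for $p>2$ every mod $p$ Langlands parameter of a $p$-adic field with values in ${}^LU_n$, $\mathrm{GSO}_n$ or $\mathrm{GSp}_n$ has a potentially diagonalizable, potentially crystalline lift of regular Hodge type. We give a short proof that treats all these groups at once. It uses no moduli stacks, no $(\varphi,\Gamma)$-modules and no induction on the rank. Its core is one dimension count, based on Tate duality for finite modules and an optimal filtration attached to wild inertia.

## 1. Introduction

Let $p>2$, let $F/\mathbb Q_p$ be an extension of finite degree $d$, and let $\Gamma=\Gamma_F$ be its absolute Galois group. Homomorphisms and cochains on Galois groups are continuous. The cyclotomic character $\epsilon$ has Hodge–Tate weight $+1$.

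**Theorem 1** (Lin [L1]). *Let $\mathcal G$ be the $L$-group ${}^LU_n$ of a unitary group, the neutral component $\mathrm{GSO}_n$ of an orthogonal similitude group, or a symplectic similitude group $\mathrm{GSp}_n$. Every Langlands parameter $\bar\rho:\Gamma\to\mathcal G(\overline{\mathbb F}_p)$ has a lift $\rho:\Gamma\to\mathcal G(\overline{\mathbb Z}_p)$ that is potentially crystalline, of regular Hodge type, and potentially diagonalizable.*

Let $G$ be the identity component of $\mathcal G$. The three properties say that the following hold for some finite $K/F$ with $\rho(\Gamma_K)\subset G$.

1. The restriction $\rho|_{\Gamma_K}$ is crystalline in a faithful representation.
2. Its Hodge–Tate cocharacter at each embedding $K\to\overline{\mathbb Q}_p$ pairs nontrivially with every root.
3. It lies on the same irreducible component of $\operatorname{Spec}(R^{\rm cris}\otimes\overline{\mathbb Q}_p)$ as a homomorphism into a maximal torus of $G_{\overline{\mathbb Z}_p}$.

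Here $R^{\rm cris}$ is the reduced, $p$-torsion-free quotient of the universal lifting ring of $\bar\rho|_{\Gamma_K}$ whose $\overline{\mathbb Q}_p$-points are the crystalline lifts of the given Hodge type [BG, BLGGT]. These properties are invariant under $G(\overline{\mathbb Z}_p)$-conjugation, so it suffices to lift a $G(\overline{\mathbb F}_p)$-conjugate of $\bar\rho$.

### Previous work

For $\mathrm{GL}_n$, after partial results such as [GHLS], Emerton and Gee constructed crystalline lifts for all $p$ using their moduli stack of $(\varphi,\Gamma)$-modules [EG, Theorem 6.4.4]. Lin treated irreducible representations and elliptic parameters [L2, L3], and $G_2$ for $p>3$ [L4]. Lee treated $\mathrm{GSp}_4$ [Lee].

The proof of Theorem 1 in [L1] is an induction over maximal parabolics, starting from the elliptic case. It requires:

- the Emerton–Gee stacks for tame groups [L5];
- the dimension estimates for those stacks in [L6];
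- the dimensions of potentially crystalline deformation rings [BG];
- the Emerton–Gee method for lifting extension classes;
- a study of quadratic equations on Herr complexes, checked for each family of groups.

The recent preprint [L7] studies crystalline lifts by algorithmic methods, again using Emerton–Gee stacks.

### What is new

Our contribution is a proof that uses none of these inputs. It gives the following statement.

**Theorem 2.** *Let $\mathcal G=G\rtimes\Delta$, where $G$ is a split connected reductive group over $\mathbb Z_p$ and $\Delta$ is finite of order prime to $p$. Put $\mathfrak g=\operatorname{Lie}G$. Suppose there is a closed embedding $\mathcal G\subset\mathrm{GL}(V)$ over $\mathbb Z_p$ such that the form $\operatorname{tr}_V(xy)$ is nondegenerate on $\mathfrak g\otimes\mathbb F_p$. Then every $\bar\rho:\Gamma\to\mathcal G(\overline{\mathbb F}_p)$ has a lift with properties 1–3.*

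*Theorem 2 implies Theorem 1.* For ${}^LU_n=\mathrm{GL}_n\rtimes\mathbb Z/2$, induce the standard representation of $\mathrm{GL}_n$. The trace form is $2\operatorname{tr}(xy)$. A lift has the same projection to $\Delta$ as $\bar\rho$, so it is again a Langlands parameter.

For $\mathrm{GSO}_n$ and $\mathrm{GSp}_n$, start with the standard representation, and let $*$ be the adjoint involution on matrices. It preserves the trace form, so its two eigenspaces are orthogonal and nondegenerate. We have $\mathfrak g=\{x:x^*=-x\}\oplus\mathbb Z_p\cdot1$ and $\operatorname{tr}(1\cdot1)=n$. This suffices if $p\nmid n$. If $p\mid n$, add the similitude character to $V$, which replaces $n$ by $n+4$. ∎

Theorem 2 also applies to $\mathrm{GL}_n$, although it gives only potentially crystalline lifts where [EG] gives crystalline ones. Through the Killing form it applies to adjoint exceptional groups for $p\ge5$ ($p\ge7$ for $E_8$). I make no priority claim for those cases.

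### The idea and its sources

We choose a parabolic $P$ with unipotent radical $U$, and form a scheme $Y$ of lifts of $\bar\rho$ equipped with a suitable reduction to $P$. Obstruction theory shows that the components of $Y$ have dimension at least $1+\dim G+d\dim U$. We then find a point of $Y$ such that any component through it in characteristic $p$ would have dimension at most $\dim G+d\dim U$. So $Y$ has a point of characteristic zero. A small perturbation makes the weights regular.

The new ingredients are the cocycle bound in Proposition 4 and the choice of $P$. That choice gives wild inertia weight $1$ and its "très ramifié" part weight $2$.

Several other ideas are borrowed. Comparing a presentation with the dimension of a special fibre follows [BIP], and schemes like $Y$ appear in [Ge]. The duality description of Serre's peu ramifié classes is used in [GHLS]. Lemma 6 adapts arguments of Kempf [Ke], Ramanan–Ramanathan [RR] and Richardson [Ri]. The final degeneration follows [BLGGT, §1.4].

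## 2. Counting cocycles

For a finite $\mathbb F_p[\Gamma]$-module $X$, put $X^\vee=\operatorname{Hom}(X,\mathbb F_p(1))$. By Tate's theorems [Se, II.5], $\Gamma$ has $p$-cohomological dimension $2$, the groups $H^i(\Gamma,X)$ and $H^{2-i}(\Gamma,X^\vee)$ are dual, and

$$\dim Z^1(\Gamma,X)-\dim H^2(\Gamma,X)=(d+1)\dim X.\tag{1}$$

Let $F_t$ be the maximal tamely ramified extension of $F$, and let $W=\Gamma_{F_t}$ be wild inertia. Define closed normal subgroups $W''\subset W'\subset W$ of $\Gamma$ as follows:

- $W'$ is the subgroup of $W$ fixing the $p$-th roots of all *units* of $F_t$;
- $W''$ is the subgroup of $W$ fixing the $p$-th roots of all elements of $F_t$.

By Kummer theory, $W''$ is the closure of $W^p[W,W]$. The value group of $F_t$ is $\mathbb Z_{(p)}$, so Kummer theory also gives

$$W'/W''\cong\mathbb F_p(1)\quad\text{as $\Gamma$-modules.}\tag{2}$$

**Lemma 3.** *Let $X$ be a finite $\mathbb F_p[\Gamma]$-module on which $W$ acts trivially.*

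*(a) $H^1(\Gamma/W',X)$ and $H^1(\Gamma/W,X^\vee)$ are exact annihilators under Tate duality.*

*(b) $\dim Z^1(\Gamma/W,X)=\dim X$ and $\dim Z^1(\Gamma/W',X)=(d+1)\dim X$.*

*Proof.* The group $\Gamma/W$ is an extension of $\widehat{\mathbb Z}$ by a group of order prime to $p$. On finite $\mathbb F_p$-modules it therefore has $H^2=0$ and $\dim H^1=\dim H^0$.

(a) Choose a finite $K\subset F_t$ such that $\Gamma_K$ acts trivially on $X$ and $\mathbb F_p(1)$. By the vanishing of $H^2$, corestriction $H^1(\Gamma_K/W,X^\vee)\to H^1(\Gamma/W,X^\vee)$ is surjective. It is adjoint to restriction, so we may replace $F$ by $K$ and then assume $X=\mathbb F_p(1)$.

A class in $K^\times/K^{\times p}$ is orthogonal to the unramified characters exactly when its valuation is divisible by $p$. This holds exactly when it is a unit times a $p$-th power in $F_t$, that is, when it vanishes on $W'$.

(b) The first formula restates $\dim H^1=\dim H^0$. By (a), the codimension of $Z^1(\Gamma/W',X)$ in $Z^1(\Gamma,X)$ is
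$$\dim H^1(\Gamma/W,X^\vee)=\dim H^0(\Gamma,X^\vee)=\dim H^2(\Gamma,X).$$
Now apply (1). ∎

Write $(W-1)X$ for the span of the elements $(w-1)x$. For $\Gamma$-modules $N\subset X$ with $(W-1)X\subset N$, define

$$N'=(W-1)N+(W'-1)X,$$
$$Z(X,N)=\{c\in Z^1(\Gamma,X): c(W)\subset N,\ c(W')\subset N'\}.$$

**Proposition 4.** *If $X$ is a finite $\mathbb F_p[\Gamma]$-module, then $\dim Z(X,N)\le\dim X+d\dim N$.*

*Proof.* First suppose that $W$ acts trivially on $N$. A cocycle with $c(W)\subset N$ is then a homomorphism on $W$, so it vanishes on $W''$. Applied to coboundaries, this shows that $W''$ acts trivially on $X$. Let $w_0\in W'$ generate $W'/W''$. Then $N'=(w_0-1)X$, so
$$\dim N'+\dim X^{W'}=\dim X.$$

The kernel of the map $Z(X,N)\to N'$, $c\mapsto c(w_0)$, consists of cocycles vanishing on $W'$. These are cocycles of $\Gamma/W'$ with values in $X^{W'}$. Reduction modulo $N$ maps this kernel to $Z^1(\Gamma/W,X^{W'}/N)$, and the cocycles reducing to zero lie in $Z^1(\Gamma/W',N)$. By Lemma 3(b),
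$$\dim Z(X,N)\le\dim N'+\dim(X^{W'}/N)+(d+1)\dim N=\dim X+d\dim N.$$

In general, put $Q=(W-1)N$. Since $Q\subset N'$, there is an exact sequence
$$0\to Z^1(\Gamma,Q)\to Z(X,N)\to Z(X/Q,N/Q)\xrightarrow{\ \delta\ }H^2(\Gamma,Q).$$
We claim that $\delta$ is already surjective on the subspace $Z^1(\Gamma/W',N/Q)$.

Let $f\in H^0(\Gamma,Q^\vee)$ annihilate the image of that subspace. Consider the connecting map of
$$0\to(N/Q)^\vee\to N^\vee\to Q^\vee\to0.$$
It sends $f$ to a class orthogonal to $H^1(\Gamma/W',N/Q)$. By Lemma 3(a), this class vanishes on $W$. Thus $f$ extends to a $W$-invariant element of $N^\vee$. Such an element kills $(W-1)N=Q$, so $f=0$. This proves the claim.

By (1) and the first case,
$$\dim Z(X,N)\le(d+1)\dim Q+\dim(X/Q)+d\dim(N/Q)=\dim X+d\dim N.\qquad∎$$

We also need this bound over larger fields. Let $(B,\mathfrak m)$ be a complete Noetherian local domain of characteristic $p$, with finite residue field and fraction field $L$. Let $X$ be an $L$-representation of $\Gamma$ spanned by a finitely generated, $\Gamma$-stable $B$-module $X^\circ$ with continuous action. Call a cocycle with values in $X$ continuous if some nonzero multiple is a continuous map to $X^\circ$.

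**Corollary 5.** *For every $L$-subrepresentation $N$ containing $(W-1)X$, we have $\dim_LZ(X,N)\le\dim_LX+d\dim_LN$.*

*Proof.* Put $N^\circ=N\cap X^\circ$. Since $(N^\circ)'$ spans $N'$, each element of $Z(X,N)$ has a nonzero multiple in $Z(X^\circ,N^\circ)$. So it suffices to bound the rank of a finitely generated submodule $C\subset Z(X^\circ,N^\circ)$.

Evaluation at suitable elements $\gamma_1,\dots,\gamma_s$ embeds $C$ in $(X^\circ)^s$. Put $X_n=X^\circ/\mathfrak m^nX^\circ$, and let $N_n\subset X_n$ and $C_n\subset X_n^s$ be the images of $N^\circ$ and $C$. Reduction maps $C$ into $Z(X_n,N_n)$, so
$$\dim_{\mathbb F_p}C_n\le\dim_{\mathbb F_p}X_n+d\dim_{\mathbb F_p}N_n.$$
For a finitely generated $B$-module $H$, the ratio of the lengths of $H/\mathfrak m^nH$ and $B/\mathfrak m^n$ tends to $\operatorname{rank}H$ [Mat, Theorem 14.8]. Apply this to $X^\circ$, $X^\circ/N^\circ$ and $(X^\circ)^s/C$. ∎

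## 3. Optimal filtrations

From now on $\mathcal G$ is as in Theorem 2. Fix a split maximal torus $T_0\subset G$ and put $\mathfrak e=\operatorname{End}V$. Extensions of scalars are usually omitted from the notation.

A rational cocharacter $\mu$ of $G$ gives $\mathbb Q$-gradings of $V$, $\mathfrak e$ and $\mathfrak g$. Put
$$\mathcal P=\mathcal G\cap\mathfrak e_{\ge0},\qquad\mathcal M=\mathcal G\cap\mathfrak e_0,\qquad U=\mathcal G\cap(1+\mathfrak e_{>0}).$$
These groups are smooth, $\mathcal P=U\rtimes\mathcal M$, and $\mu$ is central in $\mathcal M$ [CGP, §2.1]. The group $P=\mathcal P\cap G$ is parabolic, with unipotent radical $U$ and Levi subgroup $M=\mathcal M\cap G$. Write $U^-$ for the opposite unipotent group, $\mathfrak p=\mathfrak g_{\ge0}$ and $\mathfrak u=\mathfrak g_{>0}$.

The trace form pairs $\mathfrak g_j$ perfectly with $\mathfrak g_{-j}$, so it identifies $\mathfrak g/\mathfrak p$ with $\mathfrak u^*$. It also gives an orthogonal projection $\pi:\mathfrak e\to\mathfrak g$ commuting with $\operatorname{ad}\mathfrak g$.

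Suppose $u\in U$ and $u-1\in\mathfrak e_{\ge j}$, with $j>0$. Writing $u$ as a product of root elements shows that the degree $j$ component $x$ of $u-1$ lies in $\mathfrak g_j$. Moreover
$$uyu^{-1}-y\equiv[x,y]\pmod{\mathfrak g_{>i+j}}\qquad(y\in\mathfrak g_i).\tag{3}$$

Now work over an algebraically closed field $\Omega$ of characteristic $p$. Let $S=(S_1,S_2)$ be a pair of linear subspaces of $\mathfrak e$. Call $\mu$ *adapted* to $S$ if $S_i\subset\mathfrak e_{\ge i}$ for $i=1,2$. Call it *optimal* if, among adapted cocharacters, it minimizes
$$\|\mu\|^2=\sum_j j^2\dim V_j.$$
Both notions depend only on the filtration $(V_{\ge j})$. That filtration is unchanged when $\mu$ is conjugated within its own parabolic.

**Lemma 6.** *Suppose that an adapted cocharacter exists.*

*(a) An optimal $\mu$ exists, and its filtration is unique. In particular, every element of $\mathcal G(\Omega)$ normalizing $S_1$ and $S_2$ lies in $\mathcal P$.*

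*(b) Let $\mu$ be optimal, and let $\bar S_i$ be the space of degree $i$ components of elements of $S_i$. If $\bar S_1,\bar S_2\subset\mathfrak g$, then their common centralizer $\mathfrak z$ in $\mathfrak g$ lies in $\mathfrak p$.*

*Proof.* (a) The elements of $X_*(T_0)_{\mathbb Q}$ adapted to a given conjugate of $S$ form a polyhedron. It is defined by inequalities $\langle\beta,\mu\rangle\ge i$, with $\beta$ a weight of $\mathfrak e$ and $i\in\{1,2\}$. Only finitely many such polyhedra exist. Each nonempty one has a unique point of least norm, and that point is rational. This proves existence.

Any two parabolics share a maximal torus. So two optimal cocharacters can be moved into one torus without changing their filtrations. There they coincide, by strict convexity. The last assertion follows because $\mathcal G$-conjugation preserves the norm.

(b) We first show that $\mu$ is optimal for $\bar S=(\bar S_1,\bar S_2)$. Let $\mu'$ be optimal for $\bar S$. The torus generated by $\mu$ normalizes each $\bar S_i$, so by (a) it lies in the parabolic of $\mu'$. We may therefore assume that $\mu$ and $\mu'$ lie in one maximal torus.

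For small rational $t>0$, the cocharacter $\mu_t=(1-t)\mu+t\mu'$ is adapted to $S$. Indeed, each weight occurring in $S_i$ either has $\mu$-degree $>i$, or has $\mu$-degree $i$ and $\mu'$-degree $\ge i$. Hence $\|\mu'\|\le\|\mu\|\le\|\mu_t\|$, and strict convexity gives $\mu'=\mu$.

By (a), the reduced centralizer $H$ of $\bar S$ in $G$ lies in $P$. Let $x\in\mathfrak g^m$ be a basis of $\bar S_1+\bar S_2$. Its stabilizer in $\mathrm{GL}(V)$ is open in its centralizer in $\mathfrak e$, so its $\mathrm{GL}(V)$-orbit has tangent space $[\mathfrak e,x]$. The tangent space of its $G$-orbit therefore lies in $\mathfrak g^m\cap[\mathfrak e,x]$. Applying $\pi$ shows that this intersection is $[\mathfrak g,x]$. Thus $\dim H\ge\dim\mathfrak z$, and so $\mathfrak z=\operatorname{Lie}H\subset\mathfrak p$. ∎

**Lemma 7.** *Let $\mu\in X_*(T_0)_{\mathbb Q}$, and let $D$ be a derivation of a field $L\supset\mathbb F_p$, acting entrywise on matrices. If $x\in\mathfrak g_j\otimes L$ with $j>0$, then $Dx\in[x,\mathfrak g_0\otimes L]$.*

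*Proof.* As $x$ is nilpotent, $x=aJa^{-1}$ with $a\in\mathrm{GL}(V_L)$ and $J$ a Jordan matrix over $\mathbb F_p$. Hence $Dx=[(Da)a^{-1},x]$. Since $Dx\in\mathfrak g_j\otimes L$, we may apply $\pi$ and take components of degree $j$. ∎

## 4. A lift to characteristic zero

Put $\chi=\epsilon^{p-1}$, so that $\chi\equiv1\pmod p$.

**Proposition 8.** *There are a cocharacter $\lambda$ of $T_0$, with associated groups $\mathcal P=U\rtimes\mathcal M$, a finite extension $E/\mathbb Q_p$, and a homomorphism $r:\Gamma\to\mathcal P(\mathcal O_E)$ with the following properties. It lifts a $G(\overline{\mathbb F}_p)$-conjugate of $\bar\rho$, and its projection to $\mathcal M$ is $\sigma\cdot\lambda(\chi)$, where $\sigma$ is trivial on $W$.*

### Step 1. The choice of parabolic

Choose a finite field $k$ with $\bar\rho(\Gamma)\subset\mathcal G(k)$. Let $\rho_R:\Gamma\to\mathcal G(R)$ be the universal lift. The ring $R$ is complete local Noetherian, and the matrix entries of $\rho_R$ generate it topologically over the Witt ring of $k$.

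Call a prime of $R$ *unipotent* if it contains $p$ and, over an algebraic closure of its residue field, the image of $W$ lies in the unipotent radical of a Borel subgroup of $G$. The maximal ideal is unipotent by Sylow's theorem in $\mathcal G(k)$.

Choose $\eta$ minimal among unipotent primes. Put $A=R/\eta$, let $\rho_A$ be the resulting representation, and let $\Omega$ be an algebraic closure of $\operatorname{Frac}A$. Define
$$S_1=\operatorname{span}_\Omega\{\rho_A(w)-1:w\in W\},\qquad S_2=\operatorname{span}_\Omega\{\rho_A(w)-1:w\in W'\}.$$
Since $\eta$ is unipotent, a sufficiently dominant cocharacter of a suitable Borel subgroup is adapted to this pair.

Write an optimal cocharacter as $g\mu g^{-1}$, with $g\in G(\Omega)$ and $\mu\in X_*(T_0)_{\mathbb Q}$. All gradings now refer to $\mu$. Let $\lambda$ be a positive multiple of $\mu$ that lies in $X_*(T_0)$.

Only the coset $gP$ matters, and Weyl translates of the big cell cover $G/P$. So we may take $g=g_0u$ with $g_0\in G(\mathbb F_p)$ and $u\in U^-(\Omega)$. Let $L$ be the finite extension of $\operatorname{Frac}A$ generated by the $\dim U$ coordinates of $u$.

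Put $\varrho=g^{-1}\rho_Ag$. Since $W$ and $W'$ are normal in $\Gamma$, Lemma 6(a) gives $\varrho(\Gamma)\subset\mathcal P(L)$. We let $\Gamma$ act on $\mathfrak g\otimes L$ through $\varrho$.

For $w\in W$, let $x_w\in\mathfrak g_1$ be the degree $1$ component of $\varrho(w)-1$. For $w\in W'$, let $x'_w\in\mathfrak g_2$ be its degree $2$ component. Lemma 6(b) gives:

> **(∗)** No nonzero homogeneous element of $\mathfrak g\otimes\Omega$ of negative degree commutes with all the $x_w$ and all the $x'_w$.

Finally, define the subrepresentation
$$N=(W-1)\mathfrak p+\mathfrak g_{>1}\ \subset\ \mathfrak g_{\ge1}\ \subset\ \mathfrak u.$$

### Step 2. The bound $\dim A\le\dim G+d\dim N$

We apply §2 to $X=\mathfrak p$, so that $N'=(W-1)N+(W'-1)\mathfrak p$.

First, $N'$ contains $\mathfrak g_{>2}$. Indeed, for $j>2$,
$$\mathfrak g_j=\sum_{w\in W}[x_w,\mathfrak g_{j-1}]+\sum_{w\in W'}[x'_w,\mathfrak g_{j-2}],$$
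because an element of $\mathfrak g_{-j}$ orthogonal to the right side vanishes by (∗). Since $\mathfrak g_{j-1}\subset N$ and $\mathfrak g_{j-2}\subset\mathfrak p$, formula (3) gives $\mathfrak g_j\subset N'+\mathfrak g_{>j}$. Now use descending induction on $j$.

A derivation $D$ of $L$ gives a cocycle
$$c_D(\gamma)=D(\varrho(\gamma))\,\varrho(\gamma)^{-1}\in\mathfrak p.$$
For $w\in W$ we have $c_D(w)\equiv Dx_w\pmod{\mathfrak g_{>1}}$. Lemma 7 and (3) then give $c_D(w)\in N$. For $w\in W'$ we have $c_D(w)\equiv Dx'_w\pmod{\mathfrak g_{>2}}$, and likewise
$$c_D(w)\in(w-1)\mathfrak p+\mathfrak g_{>2}\subset N'.$$

To check continuity, choose a finite $A$-subalgebra $B\subset L$ with fraction field $L$, and take $X^\circ=\mathfrak p\cap g^{-1}(\mathfrak g\otimes B)g$. As $B$ is finite over $B^p$, a nonzero multiple of $D$ preserves $B$. That multiple sends $\mathfrak m_B^{n+1}$ into $\mathfrak m_B^n$, so it is continuous. Hence $c_D\in Z(\mathfrak p,N)$.

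By Cohen's structure theorem, $A$ is finite over a power series ring over $k$ in $\dim A$ variables. Thus $[L:L^p]=p^{\dim A}$, and the derivations of $L$ form an $L$-space of dimension $\dim A$.

The derivations killing the coordinates of $u$ form a subspace of codimension at most $\dim U$. On this subspace, $D\mapsto c_D$ is injective. For if also $c_D=0$, then $D$ kills the entries of $\rho_A$, hence $A$ by continuity, and hence $L$. Corollary 5 now gives
$$\dim A\le\dim U+\dim\mathfrak p+d\dim N=\dim G+d\dim N.\tag{4}$$

### Step 3. The scheme $Y$ and its fibre

Let $Y\subset(G/P)_R$ be the closed subscheme of cosets $hP$ for which $r=h^{-1}\rho_Rh$ satisfies
$$r(\Gamma)\subset\mathcal P,\qquad r(w)\in\lambda(\chi(w))\,U\quad\text{for all }w\in W.\tag{5}$$
Representatives $h$ exist Zariski locally, and the conditions do not depend on their choice.

In characteristic $p$, the second condition reads $r(W)\subset U$. So every characteristic $p$ point of $Y$ lies over a unipotent prime. Also $y_0=gP$ is a point of the geometric fibre $Y_\Omega$ over $\eta$. The tangent space of that fibre at $y_0$ is
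$$\Theta=\{\xi\in\mathfrak g:(\Gamma-1)\xi\subset\mathfrak p,\ (W-1)\xi\subset\mathfrak u\}/\mathfrak p,$$
where all spaces are now taken over $\Omega$. We claim that
$$\dim\Theta\le d\dim(\mathfrak u/N).\tag{6}$$

For $\xi\in\Theta$, define $\phi_\xi:W\to\mathfrak u/N$ by $\phi_\xi(w)=(w-1)\xi$. Because $(W-1)\mathfrak p\subset N$, this is a well-defined, $\Gamma$-equivariant homomorphism. Its kernel is closed: it is defined by the condition that $\operatorname{Ad}\rho_A(w)-1$ lie in a certain $A$-submodule of $\operatorname{End}(\mathfrak g\otimes A)$, and all such submodules are closed. So $\phi_\xi$ kills $W''$. By (2), restriction to $W'$ gives a linear map
$$\Theta\to\operatorname{Hom}_\Gamma(\mathbb F_p(1),\mathfrak u/N).$$

Let $\xi$ lie in its kernel, so that $(W'-1)\xi\subset\mathfrak g_{\ge1}$. Suppose that its lowest nonzero component $\xi_{-j}$ has $j>1$. By (3):

- for $w\in W$, the bracket $[x_w,\xi_{-j}]$ is the component of $(w-1)\xi$ of degree $1-j<0$;
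- for $w\in W'$, the bracket $[x'_w,\xi_{-j}]$ is the component of $(w-1)\xi$ of degree $2-j<1$.

Both brackets therefore vanish, contradicting (∗). So $\xi\in\mathfrak g_{\ge-1}$, and $\xi$ is orthogonal to $\mathfrak g_{>1}$. It is also orthogonal to $(W-1)\mathfrak p$, because $(W-1)\xi\subset\mathfrak u=\mathfrak p^\perp$. Under $\mathfrak g/\mathfrak p=\mathfrak u^*$, it is thus a $\Gamma$-invariant functional on $\mathfrak u/N$.

It follows that $\dim\Theta$ is at most the sum of the multiplicities of the mod $p$ cyclotomic character and the trivial character as composition factors of $\mathfrak u/N$. This gives (6) when $d\ge2$. When $d=1$ the two characters are distinct, since $p>2$, so (6) holds again.

### Step 4. The lower bound

Let $z$ be a closed point of $Y$. By properness it lies over the maximal ideal of $R$, and its residue field $k'$ is finite. Lift a representative of $z$ to a point $h_0$ of $G$ over the Witt ring of $k'$.

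Cosets infinitesimally near $z$ are uniquely of the form $h_0vP$, with $v\in U^-$ reducing to $1$. So $\widehat{\mathcal O}_{Y,z}$ represents pairs $(v,r)$, where $r$ lifts $h_0^{-1}\bar\rho h_0$ and satisfies (5). Write the projection of $r$ to $\mathcal M$ as $\sigma\cdot\lambda(\chi)$. Then $\sigma$ is a homomorphism on $\Gamma/W$.

Let $R_0$ represent the pairs $(v,\sigma)$. Since $H^2(\Gamma/W,\mathfrak g_0\otimes k')=0$, Lemma 3(b) shows that $R_0$ is a power series ring over the Witt ring of $k'$ in $\dim U+\dim M$ variables.

Mazur's obstruction argument [Maz, §1.6] gives a presentation
$$\widehat{\mathcal O}_{Y,z}\cong R_0[[t_1,\dots,t_a]]/(f_1,\dots,f_b),$$
where $a=\dim_{k'}Z^1(\Gamma,\mathfrak u\otimes k')$ and $b=\dim_{k'}H^2(\Gamma,\mathfrak u\otimes k')$.

We recall the argument. The relative tangent space has dimension $a$, which gives a surjection from $R_0[[t_1,\dots,t_a]]$. Let $J$ be its kernel and $\mathfrak n$ the maximal ideal of its source. The obstruction to lifting $r$ with its prescribed projection to $\mathcal M$ defines a map $(J/\mathfrak nJ)^*\to H^2(\Gamma,\mathfrak u\otimes k')$. A nonzero element of the kernel would split the corresponding extension of $\widehat{\mathcal O}_{Y,z}$ by $k'$ over $R_0$. That extension would then have relative tangent dimension $a+1$, which is impossible.

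By (1), $a-b=(d+1)\dim U$. Krull's height theorem shows that every irreducible component of $\operatorname{Spec}\widehat{\mathcal O}_{Y,z}$ has dimension at least
$$1+\dim U+\dim M+(d+1)\dim U=1+\dim G+d\dim U.\tag{7}$$
The same bound holds for $\mathcal O_{Y,z}$. Indeed, each of its minimal primes lies under a minimal prime of the completion, and completion preserves dimension.

### Step 5. Conclusion

Let $Z$ be a reduced irreducible component of $Y$ containing the image of $y_0$. Suppose that its generic point has characteristic $p$. That point lies over a unipotent prime contained in $\eta$, hence over $\eta$ by minimality. So $Z$ dominates $\operatorname{Spec}A$.

The geometric generic fibre $Z_\Omega$ is equidimensional and contains $y_0$, so $\dim Z_\Omega\le\dim\Theta$. Let $z$ be a closed point of $Z$. The dimension inequality [Mat, Theorem 15.5] says that $\dim\mathcal O_{Z,z}\le\dim A+\dim Z_\Omega$. With (4) and (6), this gives
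$$\dim\mathcal O_{Z,z}\le\dim G+d\dim N+d\dim(\mathfrak u/N)=\dim G+d\dim U,$$
contradicting (7).

So $Z$ has generic characteristic zero. At a closed point $z\in Z$ we therefore have $\widehat{\mathcal O}_{Y,z}[1/p]\ne0$. A maximal ideal of this ring gives a local homomorphism $\widehat{\mathcal O}_{Y,z}\to\mathcal O_E$, with $E/\mathbb Q_p$ finite. Specializing the universal $r$ proves Proposition 8. ∎

## 5. Making the weights regular

Keep $r,\sigma,\lambda$ as in Proposition 8, and write $r_M=\sigma\cdot\lambda(\chi)$. We enlarge $E$ freely and write $\mathcal O=\mathcal O_E$. Congruences are congruences of matrices on $V\otimes\mathcal O$.

**Lemma 9.** *There is an integer $m\ge1$, unaffected by enlarging $E$, with the following property. Every homomorphism $s:\Gamma\to\mathcal M(\mathcal O)$ with $s\equiv r_M\pmod{p^m}$ is the projection of a homomorphism $\rho:\Gamma\to\mathcal P(\mathcal O)$ with $\rho\equiv r\pmod p$.*

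*Proof.* Let $j>0$. Through $r_M$, an open subgroup of inertia acts on $\mathfrak g_j$ by $\epsilon^i$ for some $i\ge2$. By Tate duality, $H^2(\Gamma,\mathfrak g_j\otimes\mathcal O)$ is finite. Choose $a$ such that $p^a$ kills all these groups. Put $m=\kappa a+1$, where $\kappa$ is the number of positive degrees occurring in $\mathfrak g$.

Let $H$ be one of the corresponding groups $H^2$ for the action through $s$. Since $H^2$ commutes with reduction, $p^a$ kills $H/p^mH$. As $m>a$, Nakayama's lemma gives $p^aH=0$.

Start with the continuous map $\rho=r\,r_M^{-1}s$. It projects to $s$ and is congruent to $r$ modulo $p^m$. We correct it one degree at a time.

Suppose that $\rho\equiv r\pmod{p^{m'}}$, and that its defect $\rho(\gamma)\rho(\gamma')\rho(\gamma\gamma')^{-1}$ lies in $1+\mathfrak e_{\ge j}$. The degree $j$ component of the defect is a $2$-cocycle with values in $p^{m'}\mathfrak g_j\otimes\mathcal O$. It is therefore the coboundary of a cochain $\sum_\alpha b_\alpha X_\alpha$ with values in $p^{m'-a}\mathfrak g_j\otimes\mathcal O$. Here the $X_\alpha$ are the root vectors of degree $j$, with root homomorphisms $u_\alpha$.

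Replace $\rho$ by $\prod_\alpha u_\alpha(-b_\alpha)\cdot\rho$. The defect moves to higher degree, and $\rho\equiv r\pmod{p^{m'-a}}$. After $\kappa$ steps, $\rho$ is the required homomorphism. ∎

**Lemma 10.** *After enlarging $E$, there is a homomorphism $\sigma':\Gamma/W\to\mathcal M(\mathcal O)$, with $\sigma'\equiv\sigma\pmod{p^m}$, whose image normalizes a split maximal torus $T$ of $M_E$.*

*Proof.* The image of inertia under $\sigma$ is finite cyclic. Let $\tau$ generate it, and let $\varphi$ be the image of a Frobenius lift. Work over $\overline{\mathbb Q}_p$, and let $C$ be the identity component of the centralizer of $\tau$ in $M$. It is reductive and normalized by $\varphi$.

A semisimple automorphism preserves a Borel subgroup and a maximal torus in it [St, Theorem 7.5]. So $\tau$ fixes the sum of the positive coroots for some such pair in $M$. Thus $C$ contains a regular cocharacter of $M$, and the centralizer in $M$ of any maximal torus of $C$ is a maximal torus of $M$.

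It now suffices to find $c\in C$, arbitrarily close to $1$, such that $c\varphi$ normalizes a maximal torus of $C$. We then define $\sigma'$ by keeping $\sigma$ on inertia and replacing $\varphi$ by $c\varphi$.

Choose $\varphi_0\in C\varphi$ preserving a Borel subgroup of $C$ and a maximal torus $T_C$ in it. Consider
$$C\times T_C\to C\varphi,\qquad(h,t)\mapsto ht\varphi_0h^{-1}.$$
Its differential at $(1,t)$ has image $\operatorname{Lie}T_C+(1-\operatorname{Ad}(t\varphi_0))\operatorname{Lie}C$.

Take $t$ to be a general value of the sum of the positive coroots of $C$. This cocharacter commutes with $\varphi_0$, so $\operatorname{Ad}(t\varphi_0)$ has no eigenvalue $1$ on its nonzero weight spaces. The differential is then surjective.

The image of the map therefore contains a nonempty Zariski open set, which is $p$-adically dense in $C\varphi$. Every element of the image normalizes a maximal torus of $C$. ∎

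### Proof of Theorem 2

**Construction.** Choose a finite Galois extension $K/F$ such that $\sigma'|_{\Gamma_K}$ is unramified and takes values in $T$. This is possible because $T$ has finite index in its normalizer in $\mathcal M$. The group $\operatorname{Gal}(K/F)$ acts on $T$ through $\sigma'$. Note that $\lambda\in X_*(T)$, since $\lambda$ is central in $M$.

Choose $\nu\in X_*(T)$ that is regular in $G$ and whose weights on $V_i$ exceed its weights on $V_j$ whenever $i>j$. Any regular cocharacter plus a large multiple of $\lambda$ will do. Each translate $\delta\nu$, for $\delta\in\operatorname{Gal}(K/F)$, has the same two properties, because $\sigma'$ permutes the roots and preserves each $V_i$.

Above each embedding of $F$ in $E$, choose one embedding of $K$. A product of Lubin–Tate characters gives a crystalline character $\psi:\Gamma_K\to\mathcal O^\times$ of weight $1$ at the chosen embeddings and weight $0$ at the others. Let
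$$b\in Z^1(\Gamma,X_*(T)\otimes\mathcal O^\times)$$
represent the corestriction of $\nu\circ\psi$. Writing $\psi^\delta$ for the conjugates of $\psi$, we have
$$b|_{\Gamma_K}=\prod_{\delta\in\operatorname{Gal}(K/F)}(\delta\nu)\circ\psi^\delta.$$
At each embedding of $K$, exactly one $\psi^\delta$ has nonzero weight.

For a positive integer $\ell$, put
$$s=b^\ell\cdot\sigma'\cdot\lambda(\chi).$$
This is a homomorphism, because $b^\ell$ is a cocycle and $\lambda$ is central in $\mathcal M$. Its restriction to $\Gamma_K$ is crystalline and $T$-valued, with Hodge–Tate cocharacters of the form
$$\ell\,\delta\nu+(p-1)\lambda.\tag{8}$$

Take $\ell$ large and sufficiently divisible. Then the cocharacters (8) are regular. Also $b^\ell\equiv1\pmod{p^m}$, since $b$ takes values in a profinite subgroup of $T(E)$. Lemma 9 gives a homomorphism $\rho:\Gamma\to\mathcal P(\mathcal O)$ that projects to $s$ and lifts a conjugate of $\bar\rho$. We check its three properties.

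**Potentially crystalline.** The Bloch–Kato formula for a crystalline representation $X$ of $\Gamma_K$ is
$$\dim H^1_f(\Gamma_K,X)=\dim H^0(\Gamma_K,X)+\dim D_{\rm dR}(X)/\mathrm{Fil}^0,$$
with dimensions over $\mathbb Q_p$ [BK, Corollary 3.8.4]. If all weights of $X$ are at least $2$, then $\mathrm{Fil}^0=0$ and $H^2(\Gamma_K,X)=0$. The Euler characteristic formula then gives $H^1_f=H^1$.

Under $\rho|_{\Gamma_K}$, the space $V_{\ge j}$ is an extension of the crystalline representation $V_j$ by $V_{>j}$. By (8), all weights of $\operatorname{Hom}_E(V_j,V_{>j})$ are at least $2$. Descending induction on $j$ shows that $V$ is crystalline.

**Regular Hodge type.** The restriction $\rho|_{\Gamma_K}$ takes values in $U\rtimes T$. Its Hodge–Tate cocharacters are therefore conjugate to their projections to $T$. These are the regular cocharacters (8).

**Potentially diagonalizable.** Split maximal tori are $G(E)$-conjugate, and $G(E)$ is generated by $T_0(E)$ and the root subgroups. So some product $h=\prod_iu_{\alpha_i}(a_i)$, with $a_i\in E$, satisfies $hTh^{-1}=T_0$. Put $h(t)=\prod_iu_{\alpha_i}((1-t)a_i)$, and define
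$$\rho_t=h(t)\lambda(t)\,\rho|_{\Gamma_K}\,\lambda(t)^{-1}h(t)^{-1}.$$
Since $\rho(\Gamma_K)\subset P$, this is a homomorphism to $G(E[t])$. We have $\rho_1=\rho|_{\Gamma_K}$, while $\rho_0=hs h^{-1}|_{\Gamma_K}$ takes values in $T_0$. Every specialization is conjugate to $\rho|_{\Gamma_K}$ or $s|_{\Gamma_K}$. So all specializations are crystalline of the same Hodge type.

The entries of $\rho_t$ have bounded degree in $t$ and continuous coefficients. After enlarging $K$, we therefore have $\rho_t\equiv1\pmod{p\,\mathcal O[t]}$. The family then defines a map from the universal lifting ring over $\mathcal O$ of the trivial representation to the $p$-adic completion $\mathcal O\langle t\rangle$ of $\mathcal O[t]$.

This map factors through $R^{\rm cris}$, because an element of $\mathcal O\langle t\rangle$ vanishing at every $t\in\mathcal O$ is zero. Finally, $\mathcal O\langle t\rangle\otimes_{\mathcal O}\overline{\mathbb Q}_p$ is a domain. Hence $\rho_0$ and $\rho_1$ lie on a common irreducible component of $\operatorname{Spec}(R^{\rm cris}\otimes\overline{\mathbb Q}_p)$.

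This proves Theorem 2, and with it Theorem 1. ∎
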